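\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sch}{\mathcal S}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Equal-weight qf]{Equal-weight quadrature formulas and the problems of Bernstein and Chui}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N(t)$ be the least number of nodes of an equal-weight quadrature formula of degree $t$ on $[-1,1]$. Bernstein showed in 1937 that $N(t)$ has order $t^2$ for Lebesgue measure. We prove that $N(t)/t^2$ converges, identify the limit through an extremal problem for entire functions, and show that it lies between $0.0673$ and $0.0963$. An asymptotic formula holds for all weights of Jacobi type with an exponent above $-1/2$; for the semicircle weight it reads $N(t)\sim t^3/(16\pi^2)$. The description of positive weights used in the proof also yields Chui's conjecture on equal charges on the unit circle.
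\end{abstract}
\maketitle

\section{Introduction}

Let $\PP_t$ be the space of real polynomials of degree at most $t$, and let $\sigma$ be a probability measure on $[-1,1]$. We write $\nu(f)=\int f\,d\nu$. An \emph{$N$-point measure} is a sum $Y=\sum_{i=1}^N\delta_{y_i}$ with nodes $y_i\in[-1,1]$, which need not be distinct. It is a Chebyshev-type $(t,N,d\sigma)$ quadrature formula (qf) if
\begin{equation}
 \frac1N\sum_{i=1}^N Q(y_i)=\int Q\,d\sigma\qquad\text{for } Q\in\PP_t .
\end{equation}
The least $N$ for which such a qf exists is denoted by $N(t)$.

The problem of finding the growth of $N(t)$ goes back to Bernstein \cite{Ber1,Ber2}, who treated $d\sigma=dx/2$. He observed that $1/N$ cannot exceed the outermost weight of the Gauss qf of the same degree, and he constructed qf with $O(t^2)$ nodes. Asymptotically these two results give
\begin{equation}\label{bern}
 \tfrac14J_1(j_1)^2=0.0673\ldots\le\liminf\frac{N(t)}{t^2}\le\limsup\frac{N(t)}{t^2}\le\sqrt2,
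\end{equation}
where $j_1$ is the first positive zero of the Bessel function $J_0$. The order of $N(t)$ was found for Jacobi weights by Kuijlaars \cite{Kui1,Kui2} and Kane \cite{Kan}, under restrictions on the exponents, and for all doubling weights by Gilboa and Peled \cite{GP}. These results determine $N(t)$ up to a constant factor. The same is true of the known results on spherical designs, see \cite{BRV} and, for an explicit constant on $S^2$, \cite{XX}.

Here we remove the unknown factor. Let $d\sigma=w\,dx$ with
\begin{equation}\label{weight}
 w(x)=(1-x)^\alpha(1+x)^\beta v(x),\qquad \alpha\ge\beta>-1,\quad\alpha>-\tfrac12,
\end{equation}
where $v$ is positive and continuous on $[-1,1]$. Put $A_+=2^\beta v(1)$ and $A_-=2^\alpha v(-1)$. If $\alpha=\beta$ we assume, after a reflection, that $A_+\le A_-$. We prove that
\begin{equation}\label{main}
 \lim_{t\to\infty}\frac{N(t)}{t^{2\alpha+2}}=\frac{\kappa_\alpha}{2^{\alpha+2}A_+},
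\end{equation}
where $\kappa_\alpha\in(0,\infty)$ depends on $\alpha$ only. For large $t$, every $N\ge(1+\varepsilon)N(t)$ occurs, even with distinct nodes. To our knowledge no asymptotic formula for $N(t)$ was known for any of these weights.

For the semicircle weight the limit is $1/(16\pi^2)$. In Bernstein's case we have no closed form, but we show that
\begin{equation}\label{leg}
 \tfrac14J_1(j_1)^2<\lim_{t\to\infty}\frac{N(t)}{t^2}\le\frac1{6\sqrt3}=0.0962\ldots .
\end{equation}
So neither bound in \eqref{bern} is sharp.

We use two facts from Peherstorfer's description of positive qf \cite[Theorems 2.2 and 3.1]{Peh}. Choosing positive weights on given nodes amounts to choosing a polynomial with interlacing zeros, and the resulting qf is encoded by a finite Blaschke product. The same structure appears in the dual problem. If no Chebyshev-type qf exists, then every $N$-point measure is refuted by a polynomial $Q$ whose derivative is a fixed nonnegative polynomial times the Cauchy transform of a positive qf. The interlacing zeros let us fit $Q$ to the measure, and the Blaschke product controls the size of $Q'$.

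The Blaschke product also answers a question about equal masses on the circle. Chui \cite{Chu} conjectured in 1971 that $N$ unit charges on $\mathbb T=\{|z|=1\}$ produce the least mean field strength in $\mathbb D=\{|z|<1\}$ when they are equally spaced. Newman \cite{New} gave a lower bound independent of $N$, and an analogue in weighted $L^2$ spaces was proved in \cite{ABF}. We prove the conjecture itself, of which we know no earlier proof.

Section 2 collects the facts on positive weights. In Section 3 we characterize the cases in which no Chebyshev-type qf exists. Section 4 contains the proof of \eqref{main}, and Section 5 deals with the constant. Section 6, on Chui's conjecture, needs only Lemma \ref{pos}\,a).

\section{Basic facts on positive weights}

Parts a) and b) of the following lemma are the portion of \cite[Theorems 2.2 and 3.1\,d)]{Peh} that we need. Part c) is Schwarz's lemma.

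\begin{lemma}\label{pos}
{\rm a)} Let $\zeta_1,\dots,\zeta_n\in\mathbb T$ be distinct, $\mu_j>0$ and $\sum\mu_j=1$. Then
\begin{equation}\label{F}
 F(z):=\sum_{j=1}^n\mu_j\frac{\zeta_j+z}{\zeta_j-z}=\frac{1+B(z)}{1-B(z)},
\end{equation}
where $B$ is a Blaschke product of degree $n$ with $B(0)=0$.

{\rm b)} Let $-1\le\xi_1<\dots<\xi_m\le1$ and $\xi_j\le y_j\le\xi_{j+1}$ for $j<m$. Then
\begin{equation}\label{S}
 S(x):=\frac{\prod_{j<m}(x-y_j)}{\prod_{j\le m}(x-\xi_j)}=\sum_{j=1}^m\frac{\gamma_j}{x-\xi_j},
 \qquad\gamma_j\ge0,\quad\sum\gamma_j=1,
\end{equation}
and $-i\sin\theta\,S(\cos\theta)=F(e^{i\theta})$ for a function $F$ as in {\rm a)}.

{\rm c)} If $F$ is as in {\rm a)} and $\im\theta,\im\theta_0>0$, then
\[
 |F(e^{i\theta_0})|\le|F(e^{i\theta})|\,\frac{|\theta-\bar\theta_0|^2}{\im\theta\,\im\theta_0}.
\]
\end{lemma}

\begin{proof}
a) $F$ is rational of degree $n$ with $F(0)=1$. Its real part is positive in $\mathbb D$ and vanishes on $\mathbb T$ off the poles.

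b) Interlacing makes the residues nonnegative, and $xS(x)\to1$ as $x\to\infty$. To obtain $F$, put the mass $\gamma_j/2$ at each of the points $e^{\pm i\arccos\xi_j}$.

c) Let $a=F(e^{i\theta})$, $b=F(e^{i\theta_0})$ and $\delta=|\theta-\theta_0|/|\theta-\bar\theta_0|$. By Schwarz's lemma $\omega=(b-a)/(b+\bar a)$ satisfies $|\omega|\le\delta$. Hence $|b|=|a+\omega\bar a|/|1-\omega|\le4|a|/(1-\delta^2)$, which is the claim.
\end{proof}

\section{The Nonexistence Theorem}

For a nonempty set $\Xi=\{\xi_1<\dots<\xi_m\}\subset[-1,1]$ let $P=P_\Xi$ be the product of the factors $(x-\xi)^2$ for $\xi\in\Xi\cap(-1,1)$, of $1+x$ if $-1\in\Xi$, and of $1-x$ if $1\in\Xi$. Thus $P\ge0$ on $[-1,1]$. The degree of $P$ is the \emph{index} of $\Xi$. An $N$-point measure $Z$ is \emph{tied} to $\Xi$ if it is supported in $[\xi_1,\xi_m]$ and each open interval $(\xi_j,\xi_{j+1})$ has $Z$-mass at most $1$.

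\begin{thm}\label{char}
Let $t\ge1$, $N\ge2$, and let $\Lambda$ be a linear functional on $\PP_t$ with $\Lambda(1)=N$. Then {\rm a)}, {\rm b)} and {\rm c)} are equivalent.
\begin{itemize}
\item[a)] No $N$-point measure agrees with $\Lambda$ on $\PP_t$.
\item[b)] There are a set $\Xi$ of index $d\le t$ and an $N$-point measure $Z$ tied to $\Xi$ such that $Z\ne\Lambda$ on $\PP_t$, $Z=\Lambda$ on $\PP_{d-1}$, and $Z(P)\ge\Lambda(P)$.
\item[c)] There are a set $\Xi$ of index at most $t$ and an $N$-point measure $Z$ tied to $\Xi$, with $Z\ne\Lambda$ on $\PP_t$, such that for every $N$-point measure $Y$ some function $S$ of the form \eqref{S} satisfies
\begin{equation}\label{dual}
 \int_{-1}^1|Q'|\,|H|\,dx\le Y(Q)-\Lambda(Q).
\end{equation}
Here $Q\in\PP_t$ is a primitive of $PS$, and $H(x)=Z([-1,x])-Y([-1,x])$.
\end{itemize}
\end{thm}

\begin{proof}
a) $\Rightarrow$ b) For $z\in[-1,1]^N$ put $D_l(z)=\sum_iz_i^l-\Lambda(x^l)$. Let $k\le t$ be the least number such that $D_1,\dots,D_k$ have no common zero. For $n\in\mathbb N$ let $z^{(n)}$ minimize
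\[
 G_n=D_k^2+n\sum_{l=1}^{k-1}D_l^2
\]
on the cube. The minima are bounded. So a subsequence of $z^{(n)}$ converges to a point $z$ with $D_l(z)=0$ for $l<k$, and then $D_k(z)\neq0$. Let $Z=\sum\delta_{z_i}$ and
\[
 U_n(x)=D_k(z^{(n)})x^k+n\sum_{l=1}^{k-1}D_l(z^{(n)})x^l .
\]
At $z^{(n)}$ we have $\partial G_n/\partial z_i=2U_n'(z_i^{(n)})$. If two coordinates of $z^{(n)}$ equal $\xi\in(-1,1)$, replacing them by $\xi\pm h$ changes $G_n$ by $2h^2U_n''(\xi)+O(h^4)$, so $U_n''(\xi)\ge0$. Between two distinct interior coordinates $U_n''$ has a zero, by Rolle's theorem.

Let $U$ be a limit point of $U_n/\|U_n\|$. It is not constant, its coefficient of $x^k$ is zero or has the sign of $D_k(z)$, and
\begin{equation}\label{kkt}
\begin{gathered}
 U'(z_i)\ge0\ \text{ if } z_i<1,\qquad U'(z_i)\le0\ \text{ if } z_i>-1,\\
 U''(z_i)\ge0\ \text{ if } z_i=z_j\in(-1,1)\text{ for some } j\ne i.
\end{gathered}
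\end{equation}

Put $\Xi^\circ=\{x\in(-1,1):U'(x)=0,\ U''(x)\ge0\}$. If $-1<z_i\le z_j<1$ and $i\ne j$, then $[z_i,z_j]$ meets $\Xi^\circ$. For $z_i=z_j$ this is \eqref{kkt}. If $z_i<z_j$ and neither lies in $\Xi^\circ$, both are strict local maxima of $U$, and there is a local minimum between them.

Let $z_-$ and $z_+$ be the smallest and the largest node. We form $\Xi$ from $\Xi^\circ$ by adding $-1$ if $z_-<\min(\Xi^\circ\cup\{1\})$, and by adding $1$ if $z_+>\max(\Xi^\circ\cup\{-1\})$. Then $\Xi$ is nonempty and $Z$ is tied to $\Xi$. With $m=|\Xi|$, the index is $d=m+|\Xi^\circ|$.

It remains to compare $d$ with $k$. In $\Xi$ replace $-1$ by $z_-$ and $1$ by $z_+$, where they occur. This gives points $u_1<\dots<u_m$; they are distinct because $N\ge2$ and a multiple interior node lies in $\Xi^\circ$. Write
\[
 U'(x)=R(x)\prod_{\xi\in\Xi^\circ}(x-\xi),
\]
and let $\epsilon$ be the leading coefficient of $P$. Thus $\epsilon=-1$ if $1\in\Xi$ and $\epsilon=1$ otherwise. By \eqref{kkt} and the definition of $\Xi^\circ$,
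\[
 \epsilon(-1)^{m-j}R(u_j)\ge0,\qquad j=1,\dots,m.
\]
If $\deg R\le m-1$, these numbers are not all zero, so the divided difference $R[u_1,\dots,u_m]$ is nonzero and has sign $\epsilon$. Hence either $\deg R\ge m$, or $\deg R=m-1$ and the leading coefficient of $R$ has sign $\epsilon$. Therefore $d\le\deg U\le k$.

If $d<k$, then $Z(P)=\Lambda(P)$. If $d=k$, then $D_k(z)$ has sign $\epsilon$, and $Z(P)-\Lambda(P)=\epsilon D_k(z)>0$.

b) $\Rightarrow$ c) The function $H$ takes integer values. We have $H\le0$ to the left of $\xi_1$ and $H\ge0$ to the right of $\xi_m$. If $\xi_j<x<x'<\xi_{j+1}$, then $H(x')-H(x)\le1$, so $H(x)<0<H(x')$ is impossible. Thus there is $y_j\in[\xi_j,\xi_{j+1}]$ with $H\ge0$ on $(\xi_j,y_j)$ and $H\le0$ on $(y_j,\xi_{j+1})$.

With these $y_j$ in \eqref{S} we get $SH\ge0$ almost everywhere. Integration by parts gives
\[
 \int_{-1}^1|Q'||H|\,dx=\int_{-1}^1Q'H\,dx=Y(Q)-Z(Q).
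\]
Finally $Q-P/d\in\PP_{d-1}$, so that $Z(Q)\ge\Lambda(Q)$.

c) $\Rightarrow$ a) If $Y=\Lambda$ on $\PP_t$, then \eqref{dual} forces $Y=Z$, whereas $Z\ne\Lambda$.
\end{proof}

\begin{remark}
The alternation of multiple and simple nodes is known from extremal problems for power sums on the real line, see Arnold \cite{Arn} and Kostov \cite{Kos}. The index and the counting of sign changes come from the Markov--Krein theory \cite{KS}. Part b) gives $\Lambda(P)\le\frac12\int_{\xi_1}^{\xi_m}|P'|$, a criterion of the kind found by Kane \cite{Kan}. For the exact asymptotics we need part c).
\end{remark}

\section{Asymptotics of the number of nodes}

In this section $\sigma$ is given by \eqref{weight}. Let $\Sch_\tau$ be the space of real Schwartz functions on $\R$ whose Fourier transform is supported in $[-\tau,\tau]$. We call $c>0$ \emph{admissible} if there is a sum $X$ of unit masses on $[0,\infty)$, with $X([0,R])$ of at most polynomial growth, such that
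\begin{equation}\label{limit}
 X(f)=c\int_0^\infty f(s)\,s^{2\alpha+1}ds\qquad\text{for all even } f\in\Sch_2 .
\end{equation}
Let $\kappa_\alpha$ be the infimum of the admissible numbers.

\begin{thm}\label{asym}
The number $\kappa_\alpha$ is finite, positive and admissible, and \eqref{main} holds. Moreover, for each $\varepsilon>0$ and all sufficiently large $t$, every integer $N\ge(1+\varepsilon)N(t)$ admits a Chebyshev-type $(t,N,d\sigma)$ qf with distinct nodes in $(-1,1)$.
\end{thm}

We substitute $x=\cos(2s/t)$, $s\in I=[0,\pi t/2]$, and write $\tilde Q(s)=Q(\cos(2s/t))$. A measure $\nu$ on $[-1,1]$ is identified with its image on $I$. By $\hat\nu$ we denote the sum of the images of the latter under all maps $s\mapsto\pm s+l\pi t$, $l\in\mathbb Z$. For $f\in\Sch_\tau$, Poisson summation gives a polynomial $Q_f$ of degree at most $\tau t/2$ with
\begin{equation}\label{per}
 \tilde Q_f(s)=\sum_{l}\bigl(f(s+l\pi t)+f(-s+l\pi t)\bigr),\qquad\hat\nu(f)=\nu(Q_f).
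\end{equation}

Let $\rho$ be the density of $N\hat\sigma$, and put
\[
 c_+=2^{\alpha+2}A_+Nt^{-2\alpha-2},\qquad c_-=2^{\beta+2}A_-Nt^{-2\beta-2}.
\]
As $t\to\infty$ we have, uniformly for bounded $s>0$,
\begin{equation}\label{edge}
 \frac{\rho(s)}{c_+s^{2\alpha+1}}\to1,\qquad\frac{\rho(\pi t/2-s)}{c_-s^{2\beta+1}}\to1 .
\end{equation}
Define an even, $\pi t$-periodic function $W$ by $W(s)=c_+(1+s)^{2\alpha+1}$ for $0\le s\le\pi t/4$ and $W(\pi t/2-s)=c_-(1+s)^{2\beta+1}$ for $0\le s<\pi t/4$. Near the midpoint of $I$ both expressions have order $N/t$. By \eqref{weight} there are $C,K$, independent of $t$ and $N$, such that
\begin{equation}\label{W}
\begin{gathered}
 W(s)\le C(1+|s-u|)^KW(u),\qquad\int_s^{s+1}\rho\le CW(s),\\
 W(s)\le C\rho(s)\quad\text{if }\dist(s,\tfrac{\pi t}2\mathbb Z)\ge\tfrac14 .
\end{gathered}
\end{equation}

We consider sequences of pairs $(t,N)$ with $t\to\infty$ and suppress the index. Such a sequence is \emph{supercritical} if $c_+$ and $c_-$ converge in $(0,\infty]$ and $\lim c_+$ is infinite or exceeds an admissible number. The end point $0$ of $I$ is \emph{critical} if $\lim c_+<\infty$, and $\pi t/2$ is critical if $\lim c_-<\infty$. Always $\lim c_-\ge\lim c_+$.

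If $\beta<\alpha$, then $\pi t/2$ is not critical, and $W\ge C^{-1}\min(t^{2\alpha+1},t^{2\alpha-2\beta})$ on the right half of $I$. Since $2\alpha+1>0$, along any supercritical sequence we get
\begin{equation}\label{Wlarge}
 W\ge1/C,\qquad W(s_t)\to\infty,
\end{equation}
the latter for all $s_t\in I$ whose distance from the critical end points tends to infinity. If there are no critical end points, it holds for all $s_t$.

First we construct approximate qf with a margin in the degree.

\begin{lemma}\label{approx}
Along a supercritical sequence there are $\tau>2$, positive numbers $\eta\to0$ and, for large $t$, $N$-point measures $Y$ such that
\begin{equation}\label{ap1}
 |Y(Q)-N\sigma(Q)|\le\eta\int_I|\tilde Q'|\,W\,ds\qquad\text{if }\deg Q\le\tau t/2 .
\end{equation}
Consequently, for $f\in\Sch_\tau$ and $s\in\R$,
\begin{equation}\label{ap2}
 \Bigl|\hat Y(f)-\int_\R f\rho\Bigr|\le\eta\int_\R|f'|W,\qquad\hat Y([s,s+1])\le CW(s).
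\end{equation}
\end{lemma}

\begin{proof}
Suppose that $0$ is critical. Let $c=\lim c_+$ and let $c_0<c$ be admissible. Divide the nodes belonging to $c_0$ by $\lambda=(c/c_0)^{1/(2\alpha+2)}>1$. This gives a measure $X$ which satisfies \eqref{limit}, with the constant $c$, for all even $f\in\Sch_{2\lambda}$. Fix $\tau\in(2,2\lambda)$.

Let $\chi$ be smooth and even, with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$ and $\chi=0$ off $[-2,2]$. Put $\chi_L(s)=\chi(s/L)$ and, on $I$,
\[
 \nu=\chi_LX+(1-\chi_L)\rho\,ds .
\]
A fixed even Fourier cutoff, equal to $1$ near the origin, splits $\chi_L$ as $a_L+b_L$, where $a_L\in\Sch_{2\lambda-\tau}$ and $b_L\to0$ in the Schwartz space as $L\to\infty$. If $\deg Q\le\tau t/2$, then $a_L\tilde Q$ is an even function in $\Sch_{2\lambda}$. Therefore $|\nu(Q)-N\sigma(Q)|$ is at most
\[
 \|\tilde Q\|_\infty\Bigl(X(|b_L|)+c\int_0^\infty|b_L|s^{2\alpha+1}ds+\int_0^{2L}|\rho-cs^{2\alpha+1}|\,ds\Bigr).
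\]
If $\pi t/2$ is critical as well, we make the same modification there; the same $\tau$ serves, since $\lim c_-\ge c$. If no end point is critical, we take $\nu=N\sigma$ and $\tau=3$. Let $L\to\infty$ slowly enough. By \eqref{edge}, in all cases
\[
 |\nu(Q)-N\sigma(Q)|\le\eta_1\|\tilde Q\|_\infty,\qquad\eta_1\to0 .
\]
In particular $|\nu(I)-N|\le\eta_1$.

Define $Y$ by $Y([0,s])=\lfloor\nu([0,s])+\frac12\rfloor$. For large $t$ this is an $N$-point measure. The difference $e(s)=|Y([0,s])-\nu([0,s])|$ is at most $\frac12$, and it is at most $\eta_1$ at distance less than $L$ from a critical end point. In \eqref{ap1} we may assume $\tilde Q(\pi t/2)=0$. Then $\|\tilde Q\|_\infty\le\int_I|\tilde Q'|$, and integration by parts gives
\[
 |Y(Q)-N\sigma(Q)|\le\int_I|\tilde Q'|\,(\eta_1+e)\,ds .
\]
By \eqref{Wlarge}, $(\eta_1+e)/W\to0$ uniformly. This proves \eqref{ap1}.

The first part of \eqref{ap2} follows from \eqref{per}. For the second, apply the first to translates of a nonnegative $f\in\Sch_2$ with $f\ge1$ on $[0,1]$, and use \eqref{W}.
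\end{proof}

The next lemma turns approximate qf into exact ones.

\begin{lemma}\label{exact}
Along a supercritical sequence the following holds for all large $t$. Every linear functional $\Lambda$ on $\PP_t$ with
\begin{equation}\label{nbhd}
 |\Lambda(Q)-N\sigma(Q)|\le\frac1t\int_{-1}^1|Q'|\,dx\qquad\text{for } Q\in\PP_t
\end{equation}
agrees with an $N$-point measure on $\PP_t$.
\end{lemma}

\begin{proof}
Suppose that this fails along a subsequence. Take $Y$ from Lemma \ref{approx}, and $\Xi,Z,P,Q,H$ from Theorem \ref{char}\,c). Put $p=\tilde P$ and $q=\tilde Q'$. These are nonzero periodic functions with frequencies in $[-2,2]$. Let $h$ be the odd, $\pi t$-periodic function equal to $-H(\cos(2s/t))$ inside $I$. It is a primitive of $\hat Z-\hat Y$. By \eqref{dual}, \eqref{Wlarge}, \eqref{ap1} and \eqref{nbhd}, after enlarging $\eta\to0$,
\begin{equation}\label{small}
 \int_I|q||h|\,ds\le\eta\int_I|q|\,W\,ds .
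\end{equation}

\emph{Step 1. Choice of a centre.} There is $s_0\in\R$ with
\[
 \int_\R\frac{|q(s)|\,(W(s)+|h(s)|/\eta)}{1+(s-s_0)^2}\,ds\le2\pi\int_{s_0}^{s_0+1}|q|\,W\,ds ,
\]
because by \eqref{small} this inequality holds after integration over a period in $s_0$. Put $W_0=W(s_0)$ and translate all functions and measures so that $s_0$ becomes $0$. Normalize $q$ by $\int_0^1|q|=1$. Then \eqref{W} yields
\begin{equation}\label{loc}
 \int_\R\frac{|q|\,ds}{(1+|s|)^{K+2}}\le C,\qquad\int_\R\frac{|q||h|}{1+s^2}\,ds\le C\eta W_0 .
\end{equation}

\emph{Step 2. Limits of $q$ and $p$.} Both functions are reproduced by convolution with a fixed $\psi\in\Sch_3$, and $\psi$ decreases rapidly in horizontal strips. So \eqref{loc} gives $|q(z)|\le C(1+|z|)^{K+2}$ for $|\im z|\le2$. Along a subsequence, $q\to q_\infty\not\equiv0$ locally uniformly in the open strip.

Fix $z_0$ with $\im z_0=1$ and $q_\infty(z_0)\ne0$. By Lemma \ref{pos}\,b), $q(z)/p(z)$ is a nonzero constant multiple of $F(e^{2i(z+s_0)/t})$. Multiply $p$ by a positive constant so that $|p(z_0)|=|q(z_0)|$. Lemma \ref{pos}\,c) then gives
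\[
 |p(z)|\le|z-\bar z_0|^2|q(z)|\le C(1+|z|)^{K+4}\qquad\text{for }\im z=1 .
\]
Convolution with $\psi$ along this line extends the last bound to $|\im z|\le2$. Along a further subsequence $p\to p_\infty$, where $p_\infty(z_0)\ne0$ and $p_\infty\ge0$ on $\R$.

\emph{Step 3. A test function.} Fix $g\in\Sch_{\tau-2}$ with $g\ge0$, $g\not\equiv0$, and put $f=pg\in\Sch_\tau$. The functions $f$ and $f'$ decrease rapidly, uniformly in $t$. We have $f\ge0$, and $f$ vanishes at all points corresponding to $\Xi$. Strictly between two consecutive such points $\hat Z$ has mass at most $1$. Hence, by Bernstein's inequality in $L^1$,
\begin{equation}\label{Zf}
 \hat Z(f)\le\int_\R|f'|\le\tau\int_\R f .
\end{equation}

The zeros of $q_\infty$ are isolated. So \eqref{loc} shows that $h/W_0\to0$ in measure on bounded intervals. Given $R$, choose continuity points $a\in(-R-1,-R)$ and $b\in(R,R+1)$ of $h$ at which $h=o(W_0)$. By \eqref{ap2}, $\hat Y([a,b])=O(W_0)$, and hence also $\hat Z([a,b])=O(W_0)$. Thus $h/W_0$ is bounded on $[a,b]$, and $\int_a^b|h|=o(W_0)$. Integration by parts gives
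\[
 \int_a^bf\,d\hat Y=\int_a^bf\,d\hat Z+o(W_0).
\]
By \eqref{W} and \eqref{ap2}, the rest of $\hat Y(f)$ is at most $CW_0/R$. As $R$ is arbitrary, $\hat Y(f)\le\hat Z(f)+o(W_0)$. Together with \eqref{ap2} and \eqref{Zf} this gives
\begin{equation}\label{contra}
 \int_\R pg\,\rho\,ds\le\tau\int_\R p_\infty g\,ds+o(W_0).
\end{equation}

\emph{Step 4. The contradiction.} After passing to a subsequence there are two cases.

Case 1) $W_0\to\infty$. By \eqref{W}, $\rho\ge W_0/C$ on a subset of $[0,1]$ of measure at least $\frac12$. The function $p_\infty g$ has finitely many zeros in $[0,1]$. So the left side of \eqref{contra} is at least $W_0/C$, which is impossible.

Case 2) $W_0$ is bounded. By \eqref{Wlarge} and \eqref{edge}, along a subsequence $\rho(s)\to c\,|s-s_1|^{2\alpha+1}$ almost everywhere, for some $c>0$ and $s_1\in\R$. Fatou's lemma yields
\[
 c\int_\R p_\infty g\,|s-s_1|^{2\alpha+1}ds\le\tau\int_\R p_\infty g\,ds .
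\]
Here $g$ may be replaced by $s^{2j}g\in\Sch_{\tau-2}$. Since $p_\infty g$ has unbounded support, the probability measures proportional to $s^{2j}p_\infty g\,ds$ escape to infinity as $j\to\infty$. This contradicts $2\alpha+1>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
Take $N=N(t)$. Then $c_+$ is bounded, for otherwise Lemma \ref{exact} would apply to a subsequence of the pairs $(t,N(t)-1)$. Pass to a subsequence along which $c_+$ tends to its lower limit $c$, and let $Y$ be corresponding qf.

By \eqref{per}, $\hat Y(f)=\int f\rho$ for $f\in\Sch_2$. As before, it follows that $\hat Y([s,s+1])\le CW(s)\le C(1+|s|)^K$. So a subsequence of the measures $Y$ on $I$ converges vaguely to a sum $X$ of unit masses. By \eqref{edge} and \eqref{W}, $X$ satisfies \eqref{limit}.

To see that $c>0$, take an even $\varphi\in\Sch_1$, $\varphi\not\equiv0$, and choose $R$ so large that $f=(R^2-s^2)\varphi^2$ has $\int_0^\infty fs^{2\alpha+1}ds>0$. Then $\hat Y(f)/c_+$ has a positive limit, so $Y$ has a node in $[0,R]$. Hence $X\ne0$ and $c>0$.

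Thus $c$ is admissible, and $\kappa_\alpha\le c<\infty$. On the other hand, Lemma \ref{exact} shows that for fixed $\delta>0$ and large $t$ every $N$ with $c_+\ge\kappa_\alpha+\delta$ has the property stated there; otherwise the exceptions would contain a supercritical sequence. This proves \eqref{main} and $c=\kappa_\alpha$.

To separate the nodes we use a device of Nuij \cite{Nui}. Let $T$ be a monic polynomial of degree $N$ with real zeros, and let $\delta>0$. Passing to $T+\delta T'$ lowers each multiplicity by one and creates only simple real zeros. It moves the smallest zero to the left by at most $N\delta$ and does not increase the largest. So if the zeros of $T$ lie in $[-1,1]$, the zeros of $(1+\delta\frac d{dx})^NT$, divided by $1+2N^2\delta$, are distinct points of $(-1,1)$.

By Newton's identities this operation acts on the first $t$ power sums as an invertible triangular map, whose inverse tends to the identity as $\delta\to0$. For small $\delta$ the preimage of the moments of $N\sigma$ therefore satisfies \eqref{nbhd}. We represent it by an $N$-point measure and apply the operation.
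\end{proof}

\section{Values of the constant}

Let $j_1<j_2<\cdots$ be the positive zeros of $J_\alpha$, and put $\lambda_k=2j_k^{2\alpha}/J_{\alpha+1}(j_k)^2$. We use the following formula of Frappier and Olivier \cite{FO}, in the form given by Grozev and Rahman \cite{GR}. If $f$ is even, entire of exponential type at most $2$, and $fs^{2\alpha+1}\in L^1(0,\infty)$, then
\begin{equation}\label{bessel}
 \int_0^\infty f(s)s^{2\alpha+1}ds=\sum_{k\ge1}\lambda_kf(j_k).
\end{equation}
The next theorem tells when Bernstein's lower bound is asymptotically sharp.

\begin{thm}\label{lower}
We have $\kappa_\alpha\ge1/\lambda_1$. Equality holds if and only if all ratios $\lambda_k/\lambda_1$ are integers.
\end{thm}

\begin{proof}
Let $X$ satisfy \eqref{limit} with $c=\kappa_\alpha$. Testing with dilates of a nonnegative function gives $X([0,R])=O(R^{2\alpha+2})$. Hence \eqref{limit} extends to real even entire $f$ of type at most $2$ with $f(s)=O(|s|^{-2\alpha-3})$ on $\R$. Indeed, apply it to $f((1-\delta)s)\varphi(\delta s)$, where $\varphi\in\Sch_2$ is even and $\varphi(0)=1$, and let $\delta\to0$.

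Put $\ell_k(s)=s^{-\alpha}J_\alpha(s)/(j_k^2-s^2)$. By \eqref{bessel},
\[
 X\bigl((s^2-j_1^2)\ell_1^2\bigr)=0,\qquad X(\ell_k^2)=c\lambda_k\ell_k(j_k)^2 .
\]
The first identity shows that $X$ has a node in $[0,j_1)$ or is supported on $\{j_k\}$. By the product formula for $J_\alpha$, the function $\ell_1$ is positive and strictly decreasing on $[0,j_1]$. So $c\lambda_1>1$ in the first case. In the second case $X(\{j_k\})=c\lambda_k$ is a positive integer for every $k$. This proves the inequality and the necessity of the condition. Sufficiency follows from \eqref{bessel}.
\end{proof}

\begin{cor}
For $d\sigma=\frac2\pi\sqrt{1-x^2}\,dx$ we have $N(t)\sim t^3/(16\pi^2)$.
\end{cor}

\begin{proof}
Here $\alpha=\frac12$, $j_k=k\pi$ and $\lambda_k=\pi^3k^2$, so $\kappa_{1/2}=\pi^{-3}$. Moreover $2^{5/2}A_+=16/\pi$.
\end{proof}

For the upper bound in \eqref{leg} we need an inequality for band-limited functions.

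\begin{lemma}\label{peaks}
Let $h(s)=\int_{-n}^ng(\omega)e^{i\omega s}d\omega$ be real on $\R$ and even or odd, where $g$ is Lipschitz and $g(\pm n)=0$. Let the points $y_i$ lie in pairwise disjoint bounded open intervals which do not contain $0$ and at whose end points $h$ vanishes. Then
\[
 \sum_ih(y_i)^2\le\frac{n^2}{3\sqrt3}\int_\R h(s)^2|s|\,ds .
\]
\end{lemma}

\begin{proof}
By scaling we may take $n=1$, and we may assume that there is at least one $y_i$. Put $b=2/3$ and $u=h-bh''$. By the maximum principle, the Dirichlet Green function of $1-b\,d^2/ds^2$ on an interval $J$ lies between $0$ and $e^{-|s-y|/\sqrt b}/(2\sqrt b)$. If $h$ vanishes at the ends of $J$, the Cauchy--Schwarz inequality therefore gives $h(y)^2\le(4\sqrt b)^{-1}\int_Ju^2$ for $y\in J$.

We sum over the given intervals and, if $h(0)\ne0$, over the interval between the zeros nearest to $0$. By Plancherel's theorem,
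\[
 h(0)^2+\sum_ih(y_i)^2\le2\pi\int_{-1}^1\frac{(1+b\omega^2)^2}{4\sqrt b}|g|^2d\omega\le2\pi G\int_{-1}^1\frac{|g|^2\,d\omega}{\sqrt{1-\omega^2}} .
\]
Here $G=2/(3\sqrt3)$ is the maximum of $(1+b\omega^2)^2\sqrt{1-\omega^2}/(4\sqrt b)$, attained at $\omega^2=\frac12$.

Expand $g(\cos\varphi)=\sum_{k\ge1}a_k\sin k\varphi$ on $[0,\pi]$; we have $\sum k^2|a_k|^2<\infty$. The right side above equals $\pi^2G\sum|a_k|^2$. The classical formulas
\[
 \int_0^\pi e^{is\cos\varphi}\sin k\varphi\,\sin\varphi\,d\varphi=\pi i^{k-1}\frac{kJ_k(s)}s,\qquad
 \int_\R\frac{J_kJ_l}{|s|}\,ds=\frac{\delta_{kl}}k
\]
give $h(0)=\pi a_1/2$ and $\int h^2|s|\,ds=\pi^2\sum k|a_k|^2$. Since $G-\frac14\le G/2$,
\[
 \sum_ih(y_i)^2\le\pi^2\Bigl(\bigl(G-\tfrac14\bigr)|a_1|^2+G\sum_{k\ge2}|a_k|^2\Bigr)\le\frac G2\int_\R h^2|s|\,ds.\qedhere
\]
\end{proof}

\begin{thm}
Let $d\sigma=dx/2$ and $t\ge1$. A Chebyshev-type $(t,N,d\sigma)$ qf exists for every integer
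\begin{equation}\label{explicit}
 N>\frac{(t+4)^2}{6\sqrt3}+\frac{2(t+2)}3 .
\end{equation}
Moreover \eqref{leg} holds.
\end{thm}

\begin{proof}
Suppose that there is no such qf, and take $\Xi,Z,P$ from Theorem \ref{char}\,b). Let $\cos\theta_i$, $0<\theta_i<\pi$, be the nodes of $Z$ outside $\Xi$. We can write $P(\cos\theta)=T(\theta)^2$, where $T$ is a real trigonometric polynomial in $\theta/2$ whose frequencies in $\theta$ are at most $t/2$. Then
\[
 N\sigma(P)\le\sum_iT(\theta_i)^2,\qquad2\sigma(P)=\int_0^\pi T^2\sin\theta\,d\theta>0 .
\]

Let $\chi(\theta)=(\sin\theta/\theta)^2$. From $\sum_l(\theta+l\pi)^{-2}=\sin^{-2}\theta$ and its second derivative we get
\[
 \sum_l\chi(\theta+l\pi)^2|\theta+l\pi|\le|\sin\theta|,\qquad\sum_l\chi(\theta+l\pi)^2=1-\tfrac23\sin^2\theta .
\]
Apply Lemma \ref{peaks}, with $n=t/2+2$, to $T(\theta)\chi(\theta)$ at the points $\pm\theta_i+2l\pi$ and to $T(\theta+\pi)\chi(\theta)$ at the points $\pm\theta_i+(2l+1)\pi$. This is allowed because $Z$ is tied to $\Xi$ and the Fourier transforms are sums of tent functions. Adding the two inequalities gives
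\[
 \sum_iT(\theta_i)^2\bigl(1-\tfrac23\sin^2\theta_i\bigr)\le\frac{n^2}{3\sqrt3}\int_0^\pi T^2\sin\theta\,d\theta=\frac{(t+4)^2}{6\sqrt3}\,\sigma(P).
\]
By Bernstein's inequality in $L^1$,
\[
 \sum_iT(\theta_i)^2\sin^2\theta_i\le\frac12\int_0^\pi\bigl|(T^2\sin^2\theta)'\bigr|\,d\theta\le(t+2)\,\sigma(P).
\]
Together these estimates contradict \eqref{explicit}.

This also proves the upper bound in \eqref{leg}. By \eqref{main} the limit equals $\kappa_0/2$. For $\alpha=0$ we have $1/\lambda_1=J_1(j_1)^2/2$, and $\lambda_2/\lambda_1=J_1(j_1)^2/J_1(j_2)^2=2.327\ldots$ is not an integer. So Theorem \ref{lower} gives the strict lower bound.
\end{proof}

\section{Connection to equal charges on the unit circle}

The field of positive charges on $\mathbb T$ is a fixed function of $z$ and of the Blaschke product in \eqref{F}. Littlewood's subordination theorem bounds the means of such a function from above. Knowing the degree of $B$, we can use the same counting function to bound them from below.

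\begin{thm}\label{chui}
Let $\zeta_1,\dots,\zeta_N\in\mathbb T$, $\mu_j>0$ and $\sum\mu_j=1$. For all $p>0$ and $0<r<1$,
\begin{equation}\label{means}
 \int_{|z|=r}\Bigl|\sum_{j=1}^N\frac{\mu_j}{z-\zeta_j}\Bigr|^p|dz|\ge\int_{|z|=r}\Bigl|\frac{z^{N-1}}{z^N-1}\Bigr|^p|dz| .
\end{equation}
Equality holds if and only if the $\zeta_j$ are the vertices of a regular $N$-gon and all $\mu_j$ equal $1/N$.
\end{thm}

\begin{proof}
By Lemma \ref{pos}\,a), $z\sum\mu_j/(\zeta_j-z)=B/(1-B)$, where $B$ has degree $n\le N$ and $B(0)=0$. Put $V(\omega)=|\omega/(1-\omega)|^p$, and let $M$ denote the mean over $|z|=r$. We have to show that $M(V(B))\ge M(V(z^N))$.

Let $0<|a|<1$, and let $z_1,\dots,z_n\in\mathbb D$ be the solutions of $B(z)=a$. They are the zeros of the Blaschke product $(B-a)/(1-\bar aB)$, so $\prod|z_j|=|a|$. Jensen's formula gives
\begin{equation}\label{jensen}
\begin{split}
 M(\log|B-a|)&=\sum_{j=1}^n\log\max(r,|z_j|)\\
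 &\ge\log\max(r^N,|a|)=M(\log|z^N-a|).
\end{split}
\end{equation}

Fix $R\in(r,1)$. On $|\omega|<R$ the subharmonic function $V$ has a Riesz decomposition
\[
 V(\omega)=u(\omega)+\int_{|a|<R}\log|\omega-a|\,d\nu(a).
\]
Here $u$ is harmonic, and $\nu$ has the density $\Delta V/2\pi$, which is positive for $a\ne0$. Both $B$ and $z^N$ map the disk $|z|\le r$ into itself and fix $0$. Hence $M(u(B))=M(u(z^N))=u(0)$. Integrating \eqref{jensen} with respect to $\nu$ proves \eqref{means}.

Suppose that equality holds. By continuity it holds in \eqref{jensen} for all $|a|\le r^N$. Then $n=N$, and for these $a$ all $z_j$ lie in $|z|\le r$. For $|a|=r^N$ the relation $\prod|z_j|=r^N$ forces $|z_j|=r$. The level set $\{|B|=r^N\}$ meets every radius, so it is the circle $|z|=r$. Now $\log|B(z)/z^N|$ is harmonic in $r<|z|<1$ and vanishes on the boundary. Thus $B=e^{i\theta}z^N$, and by \eqref{F} this describes exactly the stated configurations. For these, equality is clear.
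\end{proof}

Taking $p=1$ and $\mu_j=1/N$ and integrating over $r$, we obtain Chui's conjecture.

\begin{cor}
For $\zeta_1,\dots,\zeta_N\in\mathbb T$,
\[
 \iint_{\mathbb D}\Bigl|\sum_{j=1}^N\frac1{z-\zeta_j}\Bigr|\,dx\,dy\ge\iint_{\mathbb D}\Bigl|\sum_{j=1}^N\frac1{z-e^{2\pi ij/N}}\Bigr|\,dx\,dy,
\]
with equality only for equally spaced points.
\end{cor}

\end{document}
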